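\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\HH{\mathbb{H}}
\def\WW{\mathbb{W}}
\def\I{\mathcal{I}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cM{\mathcal{M}}
\def\oM{\overline{\mathcal{M}}}
\def\A{\mathsf{A}}
\def\Ch{\mathsf{C}}
\def\P{\mathsf{P}}
\def\fg{\mathfrak{g}}
\def\ff{\mathfrak{f}}
\def\fp{\mathfrak{p}}
\def\Mod{\mathrm{Mod}}
\def\Sp{\mathrm{Sp}}
\def\Push{\mathrm{Push}}
\def\Der{\operatorname{Der}}
\def\OutDer{\operatorname{OutDer}}
\def\tr{\operatorname{tr}}
\def\qed{{\hfill $\Diamond$}}
\def\proof{\vspace{6pt}\noindent{\em Proof.} }

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}

\title{The range of algebraicity for the homology of Torelli groups}
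\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\vspace{-20pt}

\begin{abstract}
The rational homology of the Torelli group $\I_g$ is a representation
of $\Sp_{2g}(\Z)$ and vanishes above degree $3g-5$. In 2026, Gaifullin
proved that the representation is algebraic in degrees at most $g-2$.
From degree $2g-3$ to degree $3g-5$, the homology is known to be
infinite dimensional. Little is known in between.

We prove that, for $g\geq 3$, algebraicity fails in {\em every} degree
from $g-1$ to $3g-5$: symplectic transvections do not act locally
unipotently. Hence, Gaifullin's theorem accounts for all the nonzero
algebraic homology groups of $\I_g$. The proof compares two Pfaffian
relations obtained from double covers. The resulting secondary class is
then carried to all higher degrees by cup products with unipotent
coefficients.

As a consequence, $H_k(\I_g,\Q)$ is nonzero exactly when
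$0\leq k\leq 3g-5$.
\end{abstract}

\parskip=5pt

\setcounter{section}{-1}
\section{Introduction}

\subsection{Torelli groups}
Let $\Sigma$ be a closed oriented surface of genus $g$ with mapping
class group $\Mod_g$. The action on the first homology of $\Sigma$
defines the Torelli group,
$$1\rightarrow \I_g \rightarrow \Mod_g \rightarrow \Sp_{2g}(\Z)
\rightarrow 1\, .$$
The groups\footnote{Coefficients in homology and cohomology are $\Q$
unless otherwise indicated.} $H_k(\I_g)$ are the homology groups of the
moduli space of nonsingular curves equipped with a symplectic basis of
integral homology. They are representations of $\Sp_{2g}(\Z)$. For the
standard facts about mapping class groups used below, see \cite{FM}.

By Johnson's calculation \cite{J},
$$H_1(\I_g)\cong \Lambda^3H/H\, ,\qquad H=H_1(\Sigma)\, ,$$
for $g\geq 3$. The action of the discrete group $\Sp_{2g}(\Z)$ therefore
extends to the algebraic group $\Sp_{2g}$. We determine here all the
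degrees $k$ in which the same is true for $H_k(\I_g)$.

\subsection{Algebraic representations}

\subsubsection{Notation}
A representation of $\Sp_{2g}(\Z)$ over $\Q$ is {\em algebraic} if it is
the restriction of a finite dimensional representation of the algebraic
group $\Sp_{2g}$.

Let $T_c\in\Mod_g$ be the Dehn twist about a simple closed curve $c$.
A {\em transvection} is the image $t\in \Sp_{2g}(\Z)$ of $T_c$ for
a nonseparating curve $c$. All transvections are conjugate, and they act
unipotently on every algebraic representation.

\subsubsection{Low degrees}
Church and Farb \cite{CF2} formulated stability conjectures for the
representations $H_k(\I_g)$ when $g$ is large compared to $k$. Kupers and
Randal-Williams \cite{KRW} calculated the algebraic part of the stable
cohomology under a hypothesis of finite dimensionality. Minahan and
Putman \cite{MP} proved that $H_2(\I_g)$ is algebraic for $g\geq 6$. The
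general result is recent.

\begin{theorem}[Gaifullin \cite{G2}] \label{Thm:low}
For $k\leq g-2$, the representation $H_k(\I_g)$ is algebraic.
\end{theorem}

Gaifullin's argument starts by proving that transvections act unipotently
on $H_k(\I_g)$ for $k\leq g-2$.

\subsubsection{High degrees}
The other end of the homology behaves very differently.

\begin{prop}[Bestvina-Bux-Margalit \cite{BBM}] \label{Prop:cd}
For $g\geq 2$, the cohomological dimension of $\I_g$ is $3g-5$.
\end{prop}

The top group $H_{3g-5}(\I_g)$ is infinite dimensional by \cite{BBM}, and
so are the groups $H_k(\I_g)$ for $2g-3\leq k\leq 3g-6$ by \cite{G1}.
Neither these results nor Theorem~\ref{Thm:low} apply to the degrees
\begin{equation}\label{gap}
g-1\ \leq\ k\ \leq\ 2g-4\, .
\end{equation}

\subsection{The eigenvalue $-1$}
We find a single obstruction to unipotence which is present in all
degrees beyond the range of Theorem \ref{Thm:low}.

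\begin{theorem}\label{Thm:main}
Let $g\geq 3$ and $g-1\leq k\leq 3g-5$. For every transvection $t$, there
exists a class $h\in H_k(\I_g)$ such that, for all polynomials
$p\in\Q[x]$,
$$p(t)\, h=0 \ \ \Longrightarrow \ \ p(-1)=0\, .$$
\end{theorem}

If $H_k(\I_g)$ is finite dimensional, Theorem \ref{Thm:main} simply says
that $-1$ is an eigenvalue of $t$. Together, Theorems \ref{Thm:low} and
\ref{Thm:main} decide algebraicity in every degree.

\begin{corollary}\label{Cor:alg}
For $g\geq 3$ and $0\leq k\leq 3g-5$, the following are equivalent:
\begin{enumerate}
\item[(i)] $H_k(\I_g)$ is algebraic,
\item[(ii)] $H_k(\I_g)$ is a union of algebraic representations,
\item[(iii)] transvections act locally unipotently on $H_k(\I_g)$,
\item[(iv)] $k\leq g-2$.
\end{enumerate}
\end{corollary}

For most of the degrees \eqref{gap}, we know of no earlier proof that the
rational homology is nonzero.

\begin{corollary}\label{Cor:nonzero}
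For $g\geq 3$, we have $H_k(\I_g)\neq 0$ if and only if
$0\leq k\leq 3g-5$.
\end{corollary}

We do {\em not} decide whether $H_k(\I_g)$ is finite dimensional in the
range \eqref{gap}.

\subsection{First examples}

\subsubsection{Genus 3}
The range \eqref{gap} consists of the single degree $k=2$. Gaifullin
\cite{G3} has shown that $H_2(\I_3,\Z)$ is finitely generated. By Theorem
\ref{Thm:main}, $H_2(\I_3)$ is a finite dimensional representation of
$\Sp_6(\Z)$ on which every transvection has the eigenvalue $-1$.

\subsubsection{Genus 6}
The homology of $\I_6$ is algebraic in degrees $0,\ldots,4$ and infinite
dimensional in degrees $9,\ldots,13$. The four remaining groups
$$H_5(\I_6)\, ,\ \ H_6(\I_6)\, ,\ \ H_7(\I_6)\, ,\ \ H_8(\I_6)$$
are nonzero and are not algebraic.

\subsection{Outline of the proof}
Theorem \ref{Thm:main} is proven in two steps.

\noindent $\bullet$ An \'etale double cover of a curve of genus $g$ has a
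Prym variety of dimension $g-1$. The Pfaffian on the associated symplectic
local system has degree $g-1$, which forces a relation in cohomological
degree $g$. On nonsingular curves, the relation does not depend upon the
cover, but its boundary terms do. The difference between two covers is
therefore the residue of a class of degree $g-1$. In Section
\ref{Sec:level}, we calculate the residue and obtain a
$(-1)$-eigenvector of a transvection which is nonzero on an abelian
subgroup $Z\subset\I_g$.

\noindent $\bullet$ For each $k$ in the range of Theorem \ref{Thm:main},
we enlarge $Z$ to a Poincar\'e duality group $G\subset \I_g$ of dimension
$k$. On $G$, the eigenvector has a nonzero product with a class of
complementary degree. There is no reason for the latter class to extend to
$\I_g$. However, we prove in Section \ref{Sec:unip} that {\em every}
cohomology class of $G$ extends after unipotent coefficients are allowed.
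Since unipotent coefficients cannot create the eigenvalue $-1$, the
obstruction descends to $H_k(\I_g)$.

Several ingredients have a history. The use of symplectic invariant theory
to produce relations is due to Morita \cite{Mor}. Lemmas \ref{Lem:split}
and \ref{Lem:euler} are versions, for the Prym local systems of Looijenga
\cite{Loo}, of the contraction formula of Kawazumi and Morita \cite{KM}.
Their boundary terms are parallel to those in Hain's formula \cite{Hain2}
for the theta divisor on curves of compact type. Our test families contain
the nested bounding pair maps of Church and Farb \cite{CF}. The groups $G$
interpolate between $Z$ and the groups constructed by Mess
\cite{Mess}, see also \cite{BBM}. The study of Torelli groups through
unipotent completions was developed by Hain \cite{Hain1}.

\section{Double covers}\label{Sec:level}

\subsection{Chains}\label{Ssec:chains}
Let $g\geq 3$. Cut $\Sigma$ along disjoint separating curves
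$d_1,\ldots,d_{g-1}$ into subsurfaces
$$S_1\, ,\ S_2\, ,\ \ldots\, ,\ S_g$$
of genus 1, with $S_j\cap S_{j+1}=d_j$. For $2\leq j\leq g-1$, choose
disjoint nonseparating curves $c_j,c_j'\subset S_j$ which cut $S_j$ into
two pairs of pants, one bounded by $d_{j-1},c_j,c_j'$ and the other by
$c_j,c_j',d_j$. We call such a system of curves a {\em chain} $\Ch$.
The group $\Mod_g$ acts transitively on chains.

The twists $T_{d_j}$ and the bounding pair maps
$$f_j=T_{c_j}T_{c_j'}^{-1}$$
commute and lie in $\I_g$. Let
$$Z(\Ch)=\langle\, T_{d_1},f_2,\ldots,f_{g-1}\,\rangle\ \cong\ \Z^{g-1}\, .$$
The goal of Section \ref{Sec:level} is the following result.

\begin{prop}\label{Prop:eigen}
There exist a transvection $t$, a chain $\Ch$, and a class
$$\eta\in H^{g-1}(\I_g,\Lambda^gH)$$
such that $t\eta=-\eta$ and the restriction of $\eta$ to $Z(\Ch)$ is nonzero.
\end{prop}

\subsection{The Prym local system}

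\subsubsection{Moduli}
Fix two nonzero classes $\alpha,\beta\in H^1(\Sigma,\Z/2)$. Let $\cU$ be
the moduli stack of curves $C$ of genus $g$ equipped with a symplectic
isomorphism
$$H^1(C,\Z/2)\cong H^1(\Sigma,\Z/2)$$
and with \'etale double covers in the classes $\alpha$ and $\beta$, where
\begin{enumerate}
\item[$\bullet$] either $C$ is nonsingular,
\item[$\bullet$] or $C$ is a union of nonsingular curves of genus $1$ and
$g-1$ meeting at a node, and each of $\alpha$ and $\beta$ vanishes on one
of the two components.
\end{enumerate}
The stack $\cU$ is \'etale over $\oM_g$. Hence, $\cU$ and the total space
of the universal curve
$$\pi:\cC\rightarrow\cU$$
are nonsingular, and the nodal curves form a nonsingular divisor
$$i:\cD\rightarrow \cU\, .$$
Let $K\in H^2(\cC)$ be the first Chern class of $\omega_\pi$, and let
$\delta\in H^2(\cD)$ be the first Chern class of the normal bundle of $\cD$.

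Let $\HH$ be the local system on $\cU$ with fiber $H_1(C)$. The complement
$\cU^\circ=\cU\setminus\cD$ is a $(\Z/2)^2$-gerbe over the moduli stack of
nonsingular curves with level 2 structure. Therefore,
\begin{equation}\label{gerbe}
H^*(\cU^\circ,\Lambda^g\HH)=H^*(\Mod_g[2],\Lambda^gH)\, ,
\end{equation}
where $\Mod_g[2]$ is the kernel of the action of $\Mod_g$ on
$H^1(\Sigma,\Z/2)$.

\subsubsection{Twisted cohomology of the fibers}
We work with $\alpha$ until the end of Section \ref{Ssec:traces}. The
constructions for $\beta$ are identical.

The double cover determines a rank 1 local system $L$ on $\cC$ with
$L\otimes L=\Q$. We write
$$\pi^{-1}(\cD)=\cY\cup\cY'\, ,$$
where $\alpha$ is trivial on the fibers $Y$ of $\cY$ and nontrivial on the
fibers $Y'$ of $\cY'$. Let
$$\iota:\cY\rightarrow \cC\, ,\qquad q:\cY\rightarrow\cD$$
be the inclusion and the projection. Then $\iota^*L=q^*\ell$ for a rank 1
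local system $\ell$ on $\cD$ with $\ell\otimes\ell=\Q$. We usually omit the
pull-backs $\pi^*$, $\iota^*$, and $i^*$ from the notation.

For nonsingular $C$, the cohomology $H^*(C,L)$ lies in degree 1 and has
dimension $2g-2$. For $C=Y\cup Y'$, the Mayer-Vietoris sequence yields
$H^0(C,L)=0$ and
\begin{equation}\label{fiber}
H^1(C,L)=H^1(Y,L)\oplus H^1(Y',L)\, ,\qquad H^2(C,L)=H^2(Y,L)\, .
\end{equation}
Again $H^1(C,L)$ has dimension $2g-2$, and the intersection form is
nondegenerate. The map to the cohomology of a nearby fiber preserves the
form, so is an isomorphism. Hence,
$$\WW=R^1\pi_*L$$
is a symplectic local system of rank $2g-2$ on {\em all} of $\cU$.

Since $R^0\pi_*L=0$, the identity of $\WW$ lifts to a unique class in
$H^1(\cC,L\otimes\WW^\vee)$. We use index notation: $e_\mu$ denotes the
components of this class in a local frame of $\WW$, and $e^\mu$ denotes the
components in the dual frame,
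$$\pi_*(e^\mu e_\nu)=\delta^\mu_\nu\, .$$
Free indices indicate coefficients in tensor powers of $\WW$, and sums over
indices are contractions of the coefficients. All our formulas are thus
independent of the frame and are identities between global classes.

\subsubsection{Two contraction formulas}

\begin{lemma}\label{Lem:split}
For every local system $\mathbb{F}$ on $\cU$ and every
$\xi\in H^*(\cC,L\otimes\mathbb{F})$,
$$\sum_\mu e_\mu\,\pi_*(e^\mu\xi)\ =\ \xi+\iota_*q^*q_*(\xi)\, .$$
\end{lemma}

\proof
The normal bundle of $\cY$ has degree $-1$ on the fibers of $q$, so
\begin{equation}\label{minus}
q_*\,\iota^*\,\iota_*\,q^*=-1\, .
\end{equation}
Consider the morphism
$$\WW[-1]\,\oplus\, i_*\ell[-2]\ \longrightarrow\ R\pi_*L$$
given by truncation on the first summand and by $\iota_*q^*$ on the second.
By \eqref{fiber} and \eqref{minus}, the morphism induces isomorphisms on
cohomology sheaves. Hence, we need only check the formula for
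$$\xi=\sum_\nu e_\nu\, b^\nu\qquad\text{and}\qquad \xi=\iota_*q^*b\, ,$$
where $(b^\nu)\in H^*(\cU,\WW\otimes\mathbb{F})$ and
$b\in H^*(\cD,\ell\otimes\mathbb{F})$.

The classes $q_*(e_\nu)$ and $q_*(e^\mu)$ have degree $-1$ and vanish. In
the first case, the left side equals $\xi$, and $q_*(\xi)=0$. In the second
case,
$$\pi_*(e^\mu\xi)=i_*\big(q_*(e^\mu)\,b\big)=0\, ,$$
and the right side vanishes by \eqref{minus}. \qed

\begin{lemma}\label{Lem:euler}
We have $\ \sum_\mu e^\mu e_\mu=K-[\cY]\ $ in $H^2(\cC)$.
\end{lemma}

\proof
Consider first any family of nonsingular curves with $L$ nontrivial on the
fibers. The twisted cohomology of the fibers lies in degree 1. Therefore, a
class of degree 2 on the fiber square with coefficients in $L\boxtimes L$
is determined by its restriction to the fibers. By Poincar\'e duality, the
class of the diagonal is $\sum_\mu e_\mu\boxtimes e^\mu$. The restriction
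to the diagonal is the Euler class of the relative tangent bundle. After
exchanging the two odd factors, we obtain
\begin{equation}\label{smooth}
\sum_\mu e^\mu e_\mu=K\, .
\end{equation}

By \eqref{smooth} over $\cU^\circ$, the class $K-\sum_\mu e^\mu e_\mu$ is a
linear combination of the components of $\pi^{-1}(\cD)$. Let $\cD_0$ be a
connected component of $\cD$, with $\cY_0$ and $\cY'_0$ above it. Write the
part of the combination over $\cD_0$ as
$$m\,[\cY_0]+m'\,\pi^*[\cD_0]\, ,$$
and restrict to $\cY_0'$. Let $p\subset\cY_0'$ be the section given by the
node, and let $K'$ be the relative canonical class of $\cY_0'$. The
restrictions of the $e_\mu$ to $\cY'_0$ are determined fiberwise, and the
splitting \eqref{fiber} is orthogonal. Hence, $\sum_\mu e^\mu e_\mu$
restricts to $K'$ by \eqref{smooth}. Since $K$ restricts to $K'+[p]$, we
find
$$[p]=m\,[p]+m'\,\delta\ \ \in H^2(\cY_0')\, .$$
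Degrees on the fibers give $m=1$. Restriction to $p$ then gives
$m'\delta=0$ in $H^2(\cD_0)$.

The stack $\cD_0$ is proper and \'etale over $\cM_{1,1}\times\cM_{g-1,1}$,
and $-\delta$ is the sum of the two cotangent line classes at the node. The
sum has degree $2g-4>0$ on a fiber of $\cM_{g-1,1}\rightarrow\cM_{g-1}$.
Therefore $\delta\neq0$ in $H^2(\cD_0)$, and $m'=0$. \qed

\subsection{Traces}\label{Ssec:traces}
We now take coefficients in the exterior algebra $\Lambda^*\HH$. A class in
$H^a(\,\cdot\,,\Lambda^b\HH)$ has {\em parity} $a+b$, and products follow
the Koszul sign rule. Even classes are central. Since elements of positive
exterior degree are nilpotent, all power series below are finite sums.

As $\pi_*K=2g-2\neq 0$, the map $\pi^*$ is injective with any local
coefficients. By the Leray sequence, there is a class
$$z\in H^1(\cC,\HH)$$
which restricts on every fiber to the identity tensor in
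$H^1(C)\otimes H_1(C)$. After subtracting a class pulled back from $\cU$,
we may assume
\begin{equation}\label{norm}
\pi_*(Kz)=0\, .
\end{equation}
The class $z$ is even. We use the same $z$ for $\alpha$ and for $\beta$.

For an even class $a\in H^*(\cC,\Lambda^*\HH)$, define a matrix with even
entries by
$$\A(a)^\mu_\nu=\pi_*(e^\mu\, a\, e_\nu)\, ,$$
and let $\A=\A(z)$. Lemma \ref{Lem:euler}, and Lemma \ref{Lem:split} applied
to $\xi=a'e_\nu$, yield
\begin{align}
\tr\A(a)&=\pi_*(Ka)-i_*q_*(a)\, ,\label{trace}\\
\big(\A(a)\A(a')\big)^\mu_\nu&=\A(aa')^\mu_\nu+
i_*\big(q_*(e^\mu a)\,q_*(a'e_\nu)\big)\, .\label{product}
\end{align}
We apply \eqref{trace} and \eqref{product} to the telescoping sum
$$\A^m=\A(z^m)+\sum_{j=1}^{m-1}\big(\A(z^j)\A(z)-\A(z^{j+1})\big)\,\A^{m-1-j}\, .$$
For $m\geq 1$, the result is
\begin{equation}\label{power}
\tr(\A^m)=\pi_*(Kz^m)+i_*\,r_m\, ,
\end{equation}
where $r_m\in H^{m-2}(\cD,\Lambda^m\HH)$ is defined by
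\begin{equation}\label{rm}
r_m=-q_*(z^m)+\sum_{j=1}^{m-1}\ \sum_{\mu,\nu}\
q_*(e^\mu z^j)\ q_*(z\,e_\nu)\ (\A^{m-1-j})^\nu_\mu\, .
\end{equation}

\subsection{The Pfaffian relation}
We have $\A=\Omega^{-1}\mathsf{S}$ for the skew matrices
$$\Omega_{\mu\nu}=\pi_*(e_\mu e_\nu)\, ,\qquad
\mathsf{S}_{\mu\nu}=\pi_*(e_\mu\, z\, e_\nu)$$
of size $2g-2$. For a skew matrix $\mathsf{S}$ of commuting variables,
$$\exp\Big(\frac12\tr\log(1+\Omega^{-1}\mathsf{S})\Big)=
\frac{\operatorname{Pf}(\Omega+\mathsf{S})}{\operatorname{Pf}(\Omega)}$$
is a polynomial of degree $g-1$ in $\mathsf{S}$. The vanishing of the degree
$g$ term on the left is an identity among invariant polynomials, which we
may evaluate on our even class $\mathsf{S}$. Denoting the component of
exterior degree $n$ by $[\,\cdot\,]_n$, we obtain
\begin{equation}\label{pfaff}
\Big[\exp\Big(\frac12\tr\log(1+\A)\Big)\Big]_g=0
\ \ \in H^g(\cU,\Lambda^g\HH)\, .
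\end{equation}

To separate the boundary terms, let
$$\P=\exp\Big(\frac12\,\pi_*\big(K\log(1+z)\big)\Big)\, ,\qquad
r=\frac12\sum_{m\geq1}\frac{(-1)^{m-1}}{m}\,r_m\, ,$$
and define
\begin{equation}\label{rho}
\rho_\alpha=\Big[\,\P\cdot\sum_{n\geq1}\frac{\delta^{n-1}r^n}{n!}\,\Big]_g
\ \ \in H^{g-2}(\cD,\Lambda^g\HH)\, .
\end{equation}
By \eqref{power} and the self-intersection formula, relation \eqref{pfaff}
takes the form
$$[\P]_g+i_*\rho_\alpha=0\, .$$
The class $\P$ does {\em not} depend upon the double cover. The same
construction for $\beta$ therefore gives
$i_*(\rho_\beta-\rho_\alpha)=0$. By the exactness of
$$H^{g-1}(\cU^\circ,\Lambda^g\HH)\ \stackrel{\mathrm{Res}}{\longrightarrow}\
H^{g-2}(\cD,\Lambda^g\HH)\ \stackrel{i_*}{\longrightarrow}\
H^{g}(\cU,\Lambda^g\HH)$$
and by \eqref{gerbe}, there is a class
\begin{equation}\label{sec}
\gamma\in H^{g-1}(\Mod_g[2],\Lambda^gH)\, ,\qquad
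\mathrm{Res}\,\gamma=\rho_\beta-\rho_\alpha\, .
\end{equation}

\subsection{Calculation of the residue}

\subsubsection{The test family}
Let $\Ch$ be a chain for which each of $\alpha$ and $\beta$ vanishes either
on $S_1$ or on the complement of $S_1$. Contracting $d_1$ yields a nodal
surface $E\cup X$, where $E$ is the image of $S_1$, and
$$H=H_1(E)\oplus H_1(X)\, .$$

Represent the twists about the curves $c_j,c_j'$ by the standard
diffeomorphisms supported in disjoint annuli. The commuting maps
$f_2,\ldots,f_{g-1}$ define a bundle with fiber $X$,
$$\cX\rightarrow B=(S^1)^{g-2}\, ,$$
which is trivial near the node. Choose a fiberwise complex structure on
$\cX$ which is constant near the node, and a fixed complex structure on
$E$. Smoothing the node by plumbing yields a family of curves over
$B\times\Delta$, where $\Delta$ is a disk. Over $B\times 0$, the family is
$(B\times E)\cup\cX$.

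The monodromy acts trivially on $H^1(\Sigma,\Z/2)$, and a point of $E$
away from the node determines a section. Hence, both double covers extend
over the family, trivialized along the section. We obtain a map
$$B\times\Delta\rightarrow\cU$$
which meets $\cD$ transversally along $B\times0$. The class $\delta$
vanishes on $B$, and $B\times\partial\Delta$ is a classifying space for
$Z(\Ch)$. By \eqref{sec},
\begin{equation}\label{period}
\int_{B\times\partial\Delta}\gamma\ =\ \pm\int_B(\rho_\beta-\rho_\alpha)
\ \ \in\Lambda^gH\, .
\end{equation}

\subsubsection{The class $\P$}
We may calculate $\P|_B$ on a slice $B\times\{u\}$ with $u\neq0$, where the
family is the $\Sigma$-bundle with monodromy $f_2,\ldots,f_{g-1}$. The
complement in $\Sigma$ of the annuli has components $R_1,\ldots,R_{g-1}$,
where $R_j$ contains $d_j$. Each $R_j$ has Euler characteristic $-2$. Let
$$\zeta_j\in H^1(B)\otimes H$$
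be the restriction of $z$ to the constant section through a point of $R_j$.

The vector field which rotates the annuli is preserved by the twists. Extend
it to $\Sigma$ with isolated zeros. The result is a vertical vector field on
the bundle which vanishes along constant sections, with total index $-2$ in
each $R_j$. Therefore,
\begin{equation}\label{PB}
\pi_*(Kz^m)\big|_B=2\sum_{j=1}^{g-1}\zeta_j^m\, ,\qquad
\P\big|_B=\prod_{j=1}^{g-1}(1+\zeta_j)\, .
\end{equation}

Join $R_{j-1}$ to $R_j$ by an arc which crosses $c_j$ once and misses the
other annuli. The map $f_j$ changes the arc by $\pm c_j$, and the other
generators fix it. Hence,
$$s_j=\zeta_j-\zeta_{j-1}=\pm\,\theta_j\otimes[c_j]\, ,\qquad 2\leq j\leq g-1\, ,$$
where $\theta_2,\ldots,\theta_{g-1}\in H^1(B)$ is the basis dual to the
$f_j$. In particular, $s_j^2=0$.

By \eqref{norm} and \eqref{PB}, the $\zeta_j$ have sum 0, so each is a
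linear combination of $s_2,\ldots,s_{g-1}$. All the $\zeta_j$ therefore have
coefficients in $H_1(X)$. We write $\zeta=\zeta_1$. Over $B\times0$,
\begin{equation}\label{zE}
z\big|_{B\times E}=\zeta+z_E\, ,
\end{equation}
where $z_E\in H^1(E)\otimes H_1(E)$ is the identity tensor. The
$H_1(E)$-component of $z|_{\cX}$ vanishes on the fibers and, by \eqref{zE},
along the node. Hence,
\begin{equation}\label{zX}
z\big|_{\cX}\in H^1(\cX)\otimes H_1(X)\, .
\end{equation}

\subsubsection{The boundary terms}
Let $\tau=\frac12\int_Ez_E^2$. The element $\tau$ is a generator of
$\Lambda^2H_1(E)$.

\begin{lemma}\label{Lem:res}
The restriction of $\rho_\alpha$ to $B$ is as follows:
\begin{enumerate}
\item[(i)] if $\alpha$ vanishes on $X$, then $\rho_\alpha|_B$ has
coefficients in $\Lambda^gH_1(X)$,
\item[(ii)] if $\alpha$ vanishes on $E$, then
$\rho_\alpha|_B=\tau\,s_2\cdots s_{g-1}$.
\end{enumerate}
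\end{lemma}

\proof
Since $\delta|_B=0$, formula \eqref{rho} reduces to
$\rho_\alpha|_B=[\P\, r]_g$.

In case (i), we have $Y=X$ and $H^*(E,L)=0$. The classes $e_\mu$ vanish on
$B\times E$, so every push-forward in \eqref{rm}, including those in the
entries of $\A$, is an integral over the fibers of $\cX$. The claim follows
from \eqref{PB} and \eqref{zX}.

In case (ii), we have $Y=E$, and $L$ is trivial on $B\times E$. Choose the
frame according to \eqref{fiber}, with $e_1,e_2$ a basis of $H^1(E)$. The
classes $e_1,e_2$ vanish on the fibers of $\cX$, hence on $\cX$, and in
particular along the node. On $B\times E$, they are therefore pulled back
from $E$. For $\mu>2$, the classes $e_\mu$ and $e^\mu$ on $B\times E$ are
pulled back from $B$.

Let $\mathfrak{m}$ be the ideal generated by $H_1(E)$, so
$\mathfrak{m}^3=0$. We evaluate the terms of \eqref{rm} with \eqref{zE}:
\begin{enumerate}
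\item[$\bullet$] $q_*(z^m)=m(m-1)\,\zeta^{m-2}\tau$,
\item[$\bullet$] $q_*(ze_\nu)$ equals $q_*(z_Ee_\nu)\in\mathfrak{m}$ for
$\nu\leq2$ and vanishes for $\nu>2$,
\item[$\bullet$] $q_*(e^\mu z^j)$ equals
$j\,\zeta^{j-1}q_*(e^\mu z_E)\in\mathfrak{m}$ for $\mu\leq2$ and lies in
$\mathfrak{m}^2$ for $\mu>2$,
\item[$\bullet$] $\A^\nu_\mu=q_*(e^\nu z\,e_\mu)\equiv\zeta\,\delta^\nu_\mu
\mod\mathfrak{m}$ for $\mu\leq2$ and all $\nu$.
\end{enumerate}
Only $\mu=\nu\leq2$ contributes to the inner sum in \eqref{rm}. The $j$th
term is
$$j\,\zeta^{m-2}\sum_{\mu\leq2}q_*(e^\mu z_E)\,q_*(z_Ee_\mu)
\ =\ -j\,\zeta^{m-2}\,q_*(z_E^2)\ =\ -2j\,\zeta^{m-2}\tau\, .$$
Here, we have exchanged two odd factors and used
$z_E=\sum_{\mu\leq2}e_\mu\,q_*(e^\mu z_E)$. After summing over $j$,
$$r_m=-2m(m-1)\,\zeta^{m-2}\tau\, ,\qquad r=\frac{\tau}{(1+\zeta)^2}\, .$$
By \eqref{PB}, we conclude
$$\rho_\alpha\big|_B=\tau\cdot
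\Bigg[\frac{\prod_{j=2}^{g-1}(1+\zeta_j)}{1+\zeta_1}\Bigg]_{g-2}
=\tau\prod_{j=2}^{g-1}(\zeta_j-\zeta_1)
=\tau\prod_{j=2}^{g-1}(s_2+\ldots+s_j)\, .$$
Since $s_j^2=0$, the last product is $s_2\cdots s_{g-1}$. \qed

\subsection{Proof of Proposition \ref{Prop:eigen}}
Fix a chain $\Ch_0$. Choose $\alpha$ dual to a nonseparating curve in $S_1$
and $\beta$ dual to the curve $c_2\subset S_2$. Let
$$\overline\gamma\in H^{g-1}(\I_g,\Lambda^gH)$$
be the restriction of the class \eqref{sec}. We apply \eqref{period} and
Lemma \ref{Lem:res} to two chains.

\noindent $\bullet$ For $\Ch_0$, the class $\alpha$ is in case (i) and
$\beta$ is in case (ii). Modulo $\Lambda^gH_1(X)$, the period
\eqref{period} equals
$$\pm\,\tau\wedge[c_2]\wedge\cdots\wedge[c_{g-1}]\ \neq\ 0\, .$$

\noindent $\bullet$ Let $\Ch_1$ be the chain $\Ch_0$ read in the opposite
order. Since $g\geq3$, both $\alpha$ and $\beta$ vanish on $S_g$. Both are
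in case (ii), so the period is 0 and $\overline\gamma$ vanishes on
$Z(\Ch_1)$.

Let $V_0\subset H^{g-1}(\I_g,\Lambda^gH)$ be the subspace of classes which
vanish on $Z(\Ch)$ for {\em every} chain $\Ch$. The subspace $V_0$ is
preserved by $\Mod_g$. Since $\Ch_0$ and $\Ch_1$ lie in the same orbit,
$\overline\gamma$ is not invariant modulo $V_0$. The twists about
nonseparating curves generate $\Mod_g$. Hence, there is a transvection $t$
for which
$$\eta=\overline\gamma-t\,\overline\gamma\ \notin\ V_0\, .$$
The square of a Dehn twist lies in $\Mod_g[2]$, and $\overline\gamma$ is
restricted from $\Mod_g[2]$. Therefore $t^2\,\overline\gamma=\overline\gamma$
and $t\eta=-\eta$. \qed

\section{Unipotent coefficients}\label{Sec:unip}

\subsection{Overview}
Let $t$ and $\Ch$ be as in Proposition \ref{Prop:eigen}. Let
$\I_g^+\subset\Mod_g$ be the inverse image of the cyclic group generated by
$t$,
$$1\rightarrow\I_g\rightarrow\I_g^+\rightarrow\langle t\rangle\rightarrow1\, .$$
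A representation of $\I_g^+$ over $\Q$ is {\em unipotent} if it has a finite
filtration whose quotients are trivial of dimension 1. For example,
$\Lambda^gH$ is unipotent, and tensor products of unipotent representations
are unipotent.

We will construct Poincar\'e duality groups
$$Z(\Ch)\ \subset\ G\ \subset\ \I_g$$
of all dimensions from $g-1$ to $3g-5$, and extend their cohomology classes
to $\I_g^+$ with unipotent coefficients.

\subsection{The subgroups $G$}\label{Ssec:groups}
For $1\leq h\leq g-1$, let
$$\Sigma_h=S_1\cup\ldots\cup S_h$$
be the subsurface of genus $h$ bounded by $d_h$, and let $\overline\Sigma_h$
be the closed surface obtained by attaching a disk. Let
$\overline\Sigma_g=\Sigma$. The group $\Mod(\Sigma_h)$ embeds in both
$\Mod_g$ and $\Mod(\overline\Sigma_{h+1})$.

For $2\leq h\leq g-1$, the Birman sequence is
$$1\rightarrow\Push_h\rightarrow\Mod(\Sigma_h)\rightarrow
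\Mod(\overline\Sigma_h)\rightarrow1\, .$$
The kernel $\Push_h$ lies in $\I_g$ and is the fundamental group of the unit
tangent bundle of $\overline\Sigma_h$. It is a central extension
\begin{equation}\label{central}
1\rightarrow\langle T_{d_h}\rangle\rightarrow\Push_h\rightarrow
\pi_1(\overline\Sigma_h)\rightarrow1\, .
\end{equation}
The map $f_h$ lies in $\Push_h$ and pushes the disk along a nonseparating
loop.

For each $2\leq h\leq g-1$, choose $N_h$ to be one of the three groups
$$\langle f_h\rangle\ \subset\ \langle f_h,T_{d_h}\rangle\ \subset\ \Push_h\, .$$
They are the fundamental groups of closed oriented aspherical manifolds of
dimensions $n_h=1,2,3$ respectively. Define
$$G_1=\langle T_{d_1}\rangle\, ,\qquad G_h=N_h\cdot G_{h-1}\subset\Mod(\Sigma_h)\, ,
\qquad G=G_{g-1}\, .$$
The group $G_{h-1}$ centralizes $f_h$ and $T_{d_h}$, normalizes $\Push_h$,
and embeds in $\Mod(\overline\Sigma_h)$. Hence,
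\begin{equation}\label{semi}
G_h=N_h\rtimes G_{h-1}\, .
\end{equation}

The action of $G_{h-1}$ on $H^*(N_h)$ is trivial. Only $N_h=\Push_h$
requires comment: the action is trivial on
$H^1(\Push_h)=H^1(\overline\Sigma_h)$, preserves the orientation of the unit
tangent bundle, and so is trivial on $H^2$ by duality. An extension of
oriented Poincar\'e duality groups with orientation preserving action is
again such a group \cite{JW}. Therefore, $H^*(G)$ satisfies Poincar\'e
duality in dimension
$$\dim G=1+n_2+\ldots+n_{g-1}\, .$$
Every value from $g-1$ to $3g-5$ occurs, and $G$ always contains $Z(\Ch)$.

\subsection{Malcev completions}

\subsubsection{Cohomology}
For a finitely generated group $F$, let $\widehat F$ be the Malcev
completion, a pro-unipotent algebraic group over $\Q$. Restriction of
algebraic cochains defines
\begin{equation}\label{comp}
H^*(\widehat F)\rightarrow H^*(F)\, .
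\end{equation}
We require the following facts from rational homotopy theory, for groups
with finite classifying spaces:
\begin{enumerate}
\item[(i)] the map \eqref{comp} is an isomorphism if and only if the
classifying space has a Sullivan model generated in degree 1 \cite{Sul,PY},
\item[(ii)] the condition in (i) holds for $\Z$ and for the fundamental
groups of closed oriented surfaces of positive genus \cite{PY},
\item[(iii)] if the fundamental group of the base of a fibration acts
trivially on the cohomology of the fiber, then the total space has a
Sullivan model generated by the generators of the models of the base and of
the fiber \cite{Hal}.
\end{enumerate}
Applying (i-iii) to the extensions \eqref{central} and \eqref{semi}, we
obtain the following result.

\begin{lemma}\label{Lem:good}
The map $H^*(\widehat G)\rightarrow H^*(G)$ is an isomorphism.
\end{lemma}

\subsubsection{The action on the surface group}
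Let $\fg_h$, $\ff_h$, and $\fp_h$ be the Lie algebras of the Malcev
completions of $G_h$, $\pi_1(\Sigma_h)$, and $\pi_1(\overline\Sigma_h)$
respectively. Mapping classes which act trivially on homology act
pro-unipotently on $\ff_h$ and $\fp_h$. We therefore have maps to the Lie
algebras of continuous derivations and outer derivations,
\begin{equation}\label{actions}
\fg_h\rightarrow\Der\ff_h\, ,\qquad \fg_h\rightarrow\OutDer\fp_{h+1}\, .
\end{equation}

\begin{lemma}\label{Lem:faithful}
Both maps \eqref{actions} are injective for $1\leq h\leq g-1$.
\end{lemma}

\proof
Let $n\geq2$. By Labute \cite{Lab}, the enveloping algebra of the associated
graded of $\fp_n$ is
$$\Q\langle x_1,y_1,\ldots,x_n,y_n\rangle\,\Big/\,\Big(\sum_{j=1}^n[x_j,y_j]\Big)\, .$$
The word $x_jy_j$ has no overlap with itself. Hence, for each fixed $j$, the
words which do not contain $x_jy_j$ form a basis. Taking $j=n$, we see that
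$\ff_{n-1}\rightarrow\fp_n$ is injective. For $j=1$, the basis is preserved
by left and right multiplication by $x_n$ and $y_n$. An element which
commutes with $x_n$ is then a polynomial in $x_n$, and likewise for $y_n$.
By considering leading terms, we conclude that no nonzero element of $\fp_n$
commutes with both generators of the last handle. In particular, $\fp_n$ has
trivial center.

We show next that the injectivity of the first map in \eqref{actions} implies
the injectivity of the second. Place the base point on $d_h$. The derivation
of $\fp_{h+1}$ defined by an element of $\fg_h$ kills both generators of the
last handle. If the derivation is inner, it must vanish. Then so does its
restriction to $\ff_h\subset\fp_{h+1}$.

We prove the injectivity of the first map by induction on $h$. For every
$h$, the twist $T_{d_h}$ acts on $\ff_h$ by conjugation by the boundary
loop, which is nontrivial. The case $h=1$ follows.

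Let $h\geq2$, and let $v\in\fg_h$ act by 0 on $\ff_h$. Then $v$ acts by 0 on
the quotient $\fp_h$. The outer action of $\fg_h$ on $\fp_h$ factors through
the projection
$$\fg_h\rightarrow\fg_{h-1}$$
given by \eqref{semi}. By induction, $v$ lies in the kernel of the
projection. Since Malcev completion is right exact, $v$ comes from the Lie
algebra of $\widehat N_h$. It remains to check that the latter acts
faithfully on $\ff_h$.

For $N_h=\Push_h$, we use \eqref{central}. The quotient $\fp_h$ acts on
itself by the adjoint action, which is faithful. The kernel of the map to
$\fp_h$ is spanned by $\log T_{d_h}$, which acts nontrivially on $\ff_h$.
The two abelian cases follow in the same way, since $\log f_h$ has nonzero
image in $\fp_h$. \qed

\subsection{Extending classes}

\begin{prop}\label{Prop:extend}
For every class $a\in H^j(G)$, there exist a unipotent representation $U$ of
$\I_g^+$, a class $\xi\in H^j(\I_g^+,U)$, and a $G$-invariant linear map
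$\phi:U\rightarrow\Q$ such that
$$\phi_*\big(\xi|_G\big)=a\, .$$
\end{prop}

\proof
Let $\fp_g(n)$ be the quotient of $\fp_g$ by the $n$th term of the lower
central series. Let
$$\cG_n\subset\cN_n$$
be the Zariski closures of the images of $G$ and $\I_g^+$ in the algebraic
group of outer automorphisms of $\fp_g(n)$. Since $\I_g^+$ acts unipotently
on the abelianization $H$, both groups are unipotent.

The maps $\widehat G\rightarrow\cG_n$ are surjective. By Lemma
\ref{Lem:faithful} for $h=g-1$, their kernels have trivial intersection, so
$$\widehat G=\varprojlim\,\cG_n\, .$$
By Lemma \ref{Lem:good}, $a$ is pulled back from a class in $H^j(\cG_n)$ for
some $n$.

The quotient $\cN_n/\cG_n$ is an affine space. Hence, induction from $\cG_n$
to $\cN_n$ is exact \cite{CPS}, and Shapiro's lemma for algebraic groups
yields
$$H^j\big(\cN_n,\ \Q[\cN_n/\cG_n]\big)\ \stackrel{\sim}{\longrightarrow}\ H^j(\cG_n)\, .$$
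The isomorphism is restriction to $\cG_n$ followed by evaluation at the
identity coset. The coordinate ring $\Q[\cN_n/\cG_n]$ is a union of finite
dimensional representations of $\cN_n$, all of which are unipotent. Our
class therefore comes from $H^j(\cN_n,U)$ for one such representation $U$.
Let $\xi$ be the pull-back to $\I_g^+$, and let $\phi$ be the
evaluation. \qed

\subsection{Proof of Theorem \ref{Thm:main}}

\subsubsection{An eigenvector in degree $k$}
Let $g-1\leq k\leq3g-5$, and choose $G$ of dimension $k$ as in Section
\ref{Ssec:groups}. Let $\eta$ be the class of Proposition \ref{Prop:eigen}.
Since $G$ contains $Z(\Ch)$, the restriction
$$\eta|_G\in H^{g-1}(G)\otimes\Lambda^gH$$
is nonzero. By Poincar\'e duality, there is a class $a\in H^{k-g+1}(G)$ with
$\eta|_G\cup a\neq0$.

Apply Proposition \ref{Prop:extend} to $a$, and let
$$M=\Lambda^gH\otimes U\, ,\qquad
\eta'=\eta\cup\xi|_{\I_g}\ \in H^k(\I_g,M)\, .$$
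After restricting to $G$ and applying $\phi$, the class $\eta'$ becomes
$\eta|_G\cup a$. The class $\xi|_{\I_g}$ is fixed by $t$ since it extends to
$\I_g^+$. Therefore,
\begin{equation}\label{eigenk}
\eta'\neq0\, ,\qquad t\,\eta'=-\eta'\, .
\end{equation}

\subsubsection{Removing the coefficients}
We say that a $\Q[t,t^{-1}]$-module {\em avoids $-1$} if every element is
killed by $p(t)$ for some polynomial $p$ with $p(-1)\neq0$. The property is
inherited by submodules, quotients, and extensions. Theorem \ref{Thm:main}
for $t$ asserts that $H_k(\I_g)$ does not avoid $-1$.

Suppose it does. The dual $M^\vee$ is a unipotent representation of
$\I_g^+$. By induction along its filtration, using the exact sequences
$$H_k(\I_g,M_1)\rightarrow H_k(\I_g,M_2)\rightarrow H_k(\I_g,M_2/M_1)\, ,$$
the module $H_k(\I_g,M^\vee)$ also avoids $-1$. Then $t+1$ is invertible on
$H_k(\I_g,M^\vee)$, and hence on the dual space $H^k(\I_g,M)$, in
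contradiction with \eqref{eigenk}.

We have proven Theorem \ref{Thm:main} for one transvection. The others are
conjugate to it. \qed

\section{Consequences}

\subsection{Algebraicity}
We prove Corollary \ref{Cor:alg}. The implications
(i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) are immediate. If (iii) holds,
every class is killed by a power of $t-1$, so $H_k(\I_g)$ avoids $-1$.
Theorem \ref{Thm:main} then forces $k\leq g-2$. The implication
(iv) $\Rightarrow$ (i) is Theorem \ref{Thm:low}. \qed

\subsection{Nonvanishing}
We prove Corollary \ref{Cor:nonzero}. The vanishing for $k>3g-5$ follows
from Proposition \ref{Prop:cd}. For $g-1\leq k\leq3g-5$, the class $h$ of
Theorem \ref{Thm:main} is nonzero, as we see by taking $p=1$.

For $0\leq k\leq g-2$, take $G=Z(\Ch)$ and apply Proposition
\ref{Prop:extend} to a nonzero class in $H^k(G)$. We obtain
$H^k(\I_g,U)\neq0$ for a unipotent representation $U$. By the filtration of
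$U$, we conclude $H^k(\I_g)\neq0$. \qed

\begin{thebibliography}{99}

\bibitem{BBM} M. Bestvina, K.-U. Bux, and D. Margalit, {\em The dimension of
the Torelli group}, JAMS {\bf 23} (2010), 61--105.

\bibitem{CF} T. Church and B. Farb, {\em Parameterized Abel-Jacobi maps and
abelian cycles in the Torelli group}, J. Topol. {\bf 5} (2012), 15--38.

\bibitem{CF2} T. Church and B. Farb, {\em Representation theory and
homological stability}, Adv. Math. {\bf 245} (2013), 250--314.

\bibitem{CPS} E. Cline, B. Parshall, and L. Scott, {\em Induced modules and
affine quotients}, Math. Ann. {\bf 230} (1977), 1--14.

\bibitem{FM} B. Farb and D. Margalit, {\em A primer on mapping class groups},
Princeton Univ. Press, 2012.

\bibitem{G1} A. Gaifullin, {\em On infinitely generated homology of Torelli
groups}, \texttt{arXiv:1803.09311}.

\bibitem{G2} A. Gaifullin, {\em Finite generation, algebraicity, and
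representation stability for homology of Torelli groups},
\texttt{arXiv:2606.13517}.

\bibitem{G3} A. Gaifullin, {\em Finite generation of the second homology
group of the genus three Torelli group}, \texttt{arXiv:2611.20353}.

\bibitem{Hain1} R. Hain, {\em Infinitesimal presentations of the Torelli
groups}, JAMS {\bf 10} (1997), 597--651.

\bibitem{Hain2} R. Hain, {\em Normal functions and the geometry of moduli
spaces of curves}, in {\em Handbook of moduli, Vol.~I}, Int. Press, 2013,
527--578.

\bibitem{Hal} S. Halperin, {\em Lectures on minimal models}, M\'em. Soc.
Math. France {\bf 9--10} (1983).

\bibitem{J} D. Johnson, {\em The structure of the Torelli group III: the
abelianization of $\I$}, Topology {\bf 24} (1985), 127--144.

\bibitem{JW} F. E. A. Johnson and C. T. C. Wall, {\em On groups satisfying
Poincar\'e duality}, Ann. of Math. {\bf 96} (1972), 592--598.

\bibitem{KM} N. Kawazumi and S. Morita, {\em The primary approximation to the
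cohomology of the moduli space of curves and cocycles for the stable
characteristic classes}, Math. Res. Lett. {\bf 3} (1996), 629--641.

\bibitem{KRW} A. Kupers and O. Randal-Williams, {\em On the cohomology of
Torelli groups}, Forum Math. Pi {\bf 8} (2020), e7.

\bibitem{Lab} J. Labute, {\em On the descending central series of groups with
a single defining relation}, J. Algebra {\bf 14} (1970), 16--23.

\bibitem{Loo} E. Looijenga, {\em Prym representations of mapping class
groups}, Geom. Dedicata {\bf 64} (1997), 69--83.

\bibitem{Mess} G. Mess, {\em Unit tangent bundle subgroups of the mapping
class groups}, IHES preprint, 1990.

\bibitem{MP} D. Minahan and A. Putman, {\em The second rational homology of
the Torelli group}, preprint, 2025.

\bibitem{Mor} S. Morita, {\em Generators for the tautological algebra of the
moduli space of curves}, Topology {\bf 42} (2003), 787--819.

\bibitem{PY} S. Papadima and S. Yuzvinsky, {\em On rational $K[\pi,1]$ spaces
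and Koszul algebras}, J. Pure Appl. Algebra {\bf 144} (1999), 157--167.

\bibitem{Sul} D. Sullivan, {\em Infinitesimal computations in topology},
Publ. Math. IHES {\bf 47} (1977), 269--331.

\end{thebibliography}

\end{document}
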